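\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,esint,mathrsfs,a4wide}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true]{hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\Sp{\mathbb{S}^2}
\newcommand\eps{\varepsilon}
\newcommand\sym{\mathrm{sym}}
\newcommand\loc{\mathrm{loc}}
\newcommand\Id{\mathrm{Id}}
\newcommand\Sing{\mathrm{Sing}}
\newcommand\dimH{\dim_{\mathcal H}}
\newcommand\MM{\mathsf{M}}
\newcommand\FF{\mathscr{F}_{\mu,\kappa}}
\newcommand\Fz{\mathscr{F}_{\mu,0}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\Large On the optimal Hausdorff dimension of the singular set\\[1mm] of solutions to elasticity type systems}\\[5mm]
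Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study local minimizers of non-degenerate convex energies with $p$-growth which depend on the symmetrized gradient. For every $p>1$, also in the presence of a fidelity term, the singular set has Hausdorff dimension strictly less than $n-2$. We prove that this bound is optimal: if $n\ge 20$, every number in $[n-3,n-2)$ is the dimension of the singular set of a Lipschitz minimizer of a smooth autonomous energy. An explicit example shows that full regularity fails in this class in every dimension $n\ge3$.

The construction also shows that the classical bound $n-2$ for uniformly convex functionals of the full gradient is sharp in every dimension $n\ge 3$.
\end{abstract}

\section{Introduction}

This paper is concerned with the size of the singular set of local minimizers of
\begin{equation}\label{e:FF}
\FF(u)=\int_\Omega f_\mu(e(u))\,dx+\kappa\int_\Omega|u-g|^p\,dx
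\end{equation}
on $W^{1,p}(\Omega;\R^n)$. Here $\Omega\subset\R^n$ is open and bounded, $p\in(1,\infty)$, $\kappa\geq0$, $e(u)=(\nabla u+\nabla u^T)/2$, and $f_\mu$ is convex with $p$-growth (see Section~\ref{s:hp}). A model integrand is
\begin{equation}\label{e:model}
f_\mu(\xi)=\frac1p\Big((\mathbb C\xi\cdot\xi+\mu)^{p/2}-\mu^{p/2}\Big).
\end{equation}
Such energies form the bulk part of Griffith's functional for brittle materials with a nonlinear constitutive law. In that theory the regularity of Sobolev minimizers is one of the tools used to pass from weak to strong solutions \cite{CCI,CFI2}.

With this application in view, Conti, Focardi and Iurlano \cite{CFI} proved partial regularity for $n\ge3$ and $\mu>0$, with a singular set of dimension at most
\[
\big(n-(q\wedge p^*\wedge 2^*)\big)\vee0 .
\]
Here $q>2$ is a higher integrability exponent, and the stars denote Sobolev exponents. For $\kappa=0$ they obtained $(n-q)\vee 0$. If $p<\frac{2n}{n+2}$, the first bound is larger than $n-2$. They left open whether singularities occur at all. Full regularity is known in the plane \cite{CFI} and for some integrands of special structure \cite{BB}, and higher differentiability holds up to the boundary \cite{BD}.

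For smooth uniformly convex functionals of the full gradient, the singular set has dimension less than $n-2$ by a classical result (see \cite{Giusti,Mingione}). Singular minimizers were found by Ne\v cas \cite{Necas} in high dimension, by \v Sver\'ak and Yan \cite{SY00,SY02} from $\R^3$ to $\R^5$, and by Mooney and Savin \cite{MS} from $\R^3$ to $\R^2$. If $v$ is the last map, then $u=(0,0,0,v,0,\dots,0)$ is a singular minimizer of an energy \eqref{e:FF} with $p=2$ and $n\ge5$. This device does not reach the physical dimension. Recently Bhattacharya and Skorobogatova \cite{BS} gave an example for a functional of the Hessian in $\R^5$. All these maps are homogeneous with an isolated singularity, and adding variables produces singular sets of dimension at most $n-3$.

Larger singular sets are known for problems depending on $x$ \cite{FMM,JMS} and for polyconvex integrands \cite{GT}; for upper bounds in the quasiconvex case see \cite{DKMS}. To our knowledge no example of dimension greater than $n-3$ was known for a smooth, autonomous, uniformly convex integrand.

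We prove three results, each for all $p\in(1,\infty)$ and $\mu>0$.
\begin{itemize}
\item Under the hypotheses of \cite{CFI}, the singular set has dimension at most $(n-q)\vee0<n-2$ for every $\kappa\ge0$ (Theorem~\ref{t:upper}). This is a short complement to the arguments of \cite{CFI}.
\item Full regularity fails for every $n\ge3$ (Theorem~\ref{t:3d}). In $\R^3$ the map
\[
u(x)=\frac{(x_2x_3,\;x_1x_3,\;x_1x_2)}{|x|}
\]
minimizes $\Fz$ for a suitable smooth $f_\mu$.
\item The bound $n-2$ is optimal (Theorem~\ref{t:sharp}). If $n\ge20$, every number in $[n-3,n-2)$ is the dimension of the singular set of a Lipschitz minimizer of $\Fz$ for a suitable smooth $f_\mu$. For functionals of the full gradient the same holds for all $n\geq3$, with target $\R^{20}$ (Theorem~\ref{t:gradient}).
\end{itemize}
As in \cite{BS,MS,SY00}, we first choose the map and then obtain the integrand by convex extension. The use of quadratic null Lagrangians in Section~\ref{s:sharp}, and the first component of the map in Lemma~\ref{l:Z}, come from \cite{SY00,SY02}. The new ingredients there are a cancellation which allows homogeneities arbitrarily close to the critical value $1/2$, and a self-similar gluing whose gradients lie locally on smooth manifolds.

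Two questions remain open. Our integrands are not of the form \eqref{e:model}, so we do not decide full regularity for that model, in particular for the symmetrized $p$-laplacian. Moreover, for $3\le n\le19$ we only show that the best bound for \eqref{e:FF} lies between $n-3$ and $n-2$.

The paper is organized as follows. Section~\ref{s:prelim} contains the assumptions, the results of \cite{CFI} that we use, and the extension lemma. The upper bound is proved in Section~\ref{s:upper}, the three dimensional example is given in Section~\ref{s:3d}, and optimality is the subject of Section~\ref{s:sharp}. Two technical proofs are postponed to Appendix~\ref{a:tech}.

\section{Preliminaries}\label{s:prelim}

We write $\langle\cdot,\cdot\rangle$ for the Euclidean scalar product of vectors or matrices, and $(w)_{x,r}$ for the mean of $w$ over $B_r(x)$. The singular set $\Sing(u)$ consists of the points having no neighbourhood on which $u$ is of class $C^1$. Throughout,
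\[
P(x):=x_1x_2x_3\qquad(x\in\R^3).
\]

\subsection{Assumptions on the integrand}\label{s:hp}

Let $p\in(1,\infty)$ and $\mu\ge0$. We consider the same class of integrands $f_\mu:\R^{n\times n}_\sym\to\R$ as \cite{CFI}:
\begin{itemize}
\item[(Reg)] $f_\mu$ is of class $C^2$, except that for $\mu=0$ and $p<2$ it need only be $C^1$ at the origin;
\item[(Conv)] $f_\mu(0)=0$, $\nabla f_\mu(0)=0$, and for some constant $c\geq1$, wherever the Hessian is defined,
\[
c^{-1}(\mu+|\xi|^2)^{p/2-1}|\zeta|^2\le\langle\nabla^2f_\mu(\xi)\zeta,\zeta\rangle\le c\,(\mu+|\xi|^2)^{p/2-1}|\zeta|^2 .
\]
\end{itemize}
These conditions make sense on any Euclidean space. A local minimizer is a map whose energy does not decrease under compactly supported $W^{1,p}$ perturbations.

\subsection{The nonlinear potential $V_\mu$}

Set $V_\mu(\xi):=(\mu+|\xi|^2)^{(p-2)/4}\xi$. For $\mu>0$ this is a diffeomorphism of $\R^{n\times n}_\sym$, and $|V_\mu(\xi)-V_\mu(\xi')|$ is comparable to $(\mu+|\xi|^2+|\xi'|^2)^{(p-2)/4}|\xi-\xi'|$ (cf.\ \cite[Lemma~2.4]{CFI}). Hence, for $\xi'$ in a bounded set and all $\xi$,
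\begin{equation}\label{e:V}
|\xi-\xi'|^p\le C\Big(|V_\mu(\xi)-V_\mu(\xi')|^{p\wedge2}+|V_\mu(\xi)-V_\mu(\xi')|^2\Big).
\end{equation}
Item (i) below is \cite[Proposition~4.1]{CFI}. Item (ii) is the description of the regular set established in the proofs of \cite[Theorems~4.7 and 4.9]{CFI}.

\begin{theorem}[\cite{CFI}]\label{t:CFI}
Let $n\ge3$, $p\in(1,\infty)$, $\mu>0$, $\kappa\ge0$, and let $f_\mu$ satisfy {\rm(Reg)} and {\rm(Conv)}. Let $g\in L^\infty(\Omega;\R^n)$, and also $g\in W^{1,p}(\Omega;\R^n)$ if $p>2$. Let $u$ be a local minimizer of $\FF$ and $W:=V_\mu(e(u))$. Then
\begin{itemize}
\item[(i)] $W\in W^{1,q}_\loc(\Omega;\R^{n\times n}_\sym)$ for some $q>2$ independent of $u$;
\item[(ii)] $x\notin\Sing(u)$ if, as $r\downarrow0$, the means $(W)_{x,r}$, $(u)_{x,r}$, $(\nabla u)_{x,r}$ remain bounded and
\[
\fint_{B_r(x)}|W-(W)_{x,r}|^2dy+\fint_{B_r(x)}|u-(u)_{x,r}|^pdy\to0 .
\]
\end{itemize}
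\end{theorem}

\subsection{Convex extensions}

The next lemma is a variant of the extension results of \cite{MS,SY00}, adapted to $p$-growth and to compact sets that need not be manifolds. It is proved in Appendix~\ref{a:tech}.

\begin{lemma}\label{l:ext}
Let $K$ be a compact subset of a Euclidean space $X$, and let $h$ be smooth near $K$. Assume that
\begin{itemize}
\item[(a)] $h(\xi')-h(\xi)-\langle\nabla h(\xi),\xi'-\xi\rangle>0$ for all distinct $\xi,\xi'\in K$;
\item[(b)] every $\xi\in K$ has a neighbourhood in $K$ contained in a smooth embedded submanifold $S$ such that $\nabla^2h(\xi)$ is positive definite on $T_\xi S$.
\end{itemize}
Let $p\in(1,\infty)$ and $\mu\ge0$. If $\mu=0$, assume that $0$ is not in the convex hull of $K$. Then there is $f_\mu:X\to\R$ satisfying {\rm(Reg)} and {\rm(Conv)}, of class $C^\infty$ (away from $0$ if $\mu=0$), such that $\nabla f_\mu-\nabla h$ is constant on $K$.
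\end{lemma}

\begin{corollary}\label{c:real}
Let $K\subset\R^{n\times n}_\sym$ and $h$ satisfy {\rm(a)} and {\rm(b)}. Let $u$ be Lipschitz on $\Omega$, with $e(u)\in K$ a.e.\ and $\Div\nabla h(e(u))=0$ in distributions. Then for all $p\in(1,\infty)$ and $\mu>0$ there is a smooth $f_\mu$ satisfying {\rm(Reg)} and {\rm(Conv)} such that $u$ is a local minimizer of $\Fz$, and of $\FF$ with $g=u$ for every $\kappa>0$.

For $\mu=0$ the same holds for $u(x)+tx$ with $t$ large, with $f_0$ smooth away from the origin.
\end{corollary}
\begin{proof}
The integrand of Lemma~\ref{l:ext} satisfies $\Div\nabla f_\mu(e(u))=0$, so $u$ minimizes $\Fz$ by convexity. If $g=u$, the second term in \eqref{e:FF} is minimal at $u$ as well. For $\mu=0$, translate $K$ and $h$ by $t\,\Id$, so that the trace is positive on $K+t\,\Id$.
\end{proof}

In particular, all the examples for \eqref{e:FF} given below extend to $\kappa>0$ and to $\mu=0$ in this sense.

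\section{The estimate on the Hausdorff dimension}\label{s:upper}

The exponent $p^*\wedge2^*$ enters the bound of \cite{CFI} through the conditions on $u$ and $\nabla u$ in Theorem~\ref{t:CFI}(ii). We show that these follow from the decay of the oscillation of $W$.

\begin{theorem}\label{t:upper}
Under the assumptions of Theorem~\ref{t:CFI},
\[
\dimH\Sing(u)\le(n-q)\vee0<n-2,
\]
and $u\in C^{1,\alpha}_\loc(\Omega\setminus\Sing(u);\R^n)$ for every $\alpha\in(0,1)$.
\end{theorem}
\begin{proof}
Fix $s$ with $(n-q)\vee0<s<n$, and set $\delta:=(s-n+q)/q>0$. By \cite[Proposition~2.7]{Giusti}, at $\mathcal H^s$-a.e.\ $x\in\Omega$ we have $\int_{B_r(x)}|\nabla W|^q\,dy\le r^s$ for all small $r$. At such a point Poincar\'e's inequality gives
\[
\fint_{B_r(x)}|W-(W)_{x,r}|^2dy\le Cr^{2\delta}.
\]
Summing over dyadic radii we see that $(W)_{x,r}$ is bounded, and hence so is $\xi_r:=V_\mu^{-1}((W)_{x,r})$. By Korn's inequality and \eqref{e:V},
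\[
\fint_{B_r(x)}|\nabla u-(\nabla u)_{x,r}|^pdy\le C\fint_{B_r(x)}|e(u)-\xi_r|^pdy\le Cr^{\delta(p\wedge2)}.
\]
A second dyadic summation shows that $(\nabla u)_{x,r}$ and $\fint_{B_r(x)}|\nabla u|^pdy$ are bounded. Then $\fint_{B_r(x)}|u-(u)_{x,r}|^pdy\le Cr^p$, so $(u)_{x,r}$ is bounded too. By Theorem~\ref{t:CFI}(ii), $x\notin\Sing(u)$. Thus $\mathcal H^s(\Sing(u))=0$.

On $\Omega\setminus\Sing(u)$ the strain is continuous, so $u\in W^{2,2}_\loc$ there by Theorem~\ref{t:CFI}(i). Differentiating the equilibrium system gives
\[
\Div\big(\nabla^2f_\mu(e(u))\,e(\partial_ku)\big)=\kappa p\,\partial_k\big(|u-g|^{p-2}(u-g)\big).
\]
The coefficients are continuous and satisfy the Legendre--Hadamard condition, and the right hand side is the derivative of a locally bounded field. Linear theory \cite[Chapters~5 and 7]{GM} yields $\partial_ku\in C^{0,\alpha}_\loc$ for all $\alpha<1$.
\end{proof}

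\section{A singular minimizer in dimension three}\label{s:3d}

On $\R^3\setminus\{0\}$, with $r=|x|$, consider
\[
u:=\frac{\nabla P}{r},\qquad
\sigma:=\frac{\nabla^2P}{r}+\frac{x\otimes\nabla P+\nabla P\otimes x}{r^3}-\frac{P}{r^3}\,\Id+3P\,\frac{x\otimes x}{r^5}.
\]
The polynomial $P$ is harmonic and homogeneous of degree three. Hence the divergences of the four terms of $\sigma$, signs included, are
\[
-\frac{2\nabla P}{r^3},\qquad \frac{3\nabla P}{r^3}-\frac{9Px}{r^5},\qquad-\frac{\nabla P}{r^3}+\frac{3Px}{r^5},\qquad\frac{6Px}{r^5}.
\]
Their sum vanishes. Since $\sigma$ is bounded, $\Div\sigma=0$ in distributions on $\R^3$.

Both $E:=e(u)$ and $\sigma$ are homogeneous of degree zero. For $\omega\in\Sp$ and $\{i,j,k\}=\{1,2,3\}$ set $\theta_k:=1-\omega_k^2+3\omega_i^2\omega_j^2$. At $\omega$ we have
\begin{equation}\label{e:entries}
E_{ii}=-P,\qquad E_{ij}=\tfrac12(\omega_k+\omega_k^3),\qquad
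\sigma_{ii}=(1+3\omega_i^2)P,\qquad\sigma_{ij}=(1+\theta_k)\omega_k .
\end{equation}
Moreover, with $t=\omega_k^2$,
\begin{equation}\label{e:theta}
1-t\le\theta_k\le(1-t)\big(1+\tfrac34(1-t)\big),\qquad\text{hence}\qquad \theta_k\le2(1-t),\quad t\,\theta_k\le1-t .
\end{equation}
The energy density at the strain $E(\omega)$ will be, up to an affine function,
\[
\Phi(\omega):=\tfrac12(\omega_1^4+\omega_2^4+\omega_3^4)-3P(\omega)^2 .
\]
We need the following elementary bound, proved in Appendix~\ref{a:tech}.

\begin{lemma}\label{l:cubic}
Let $\omega,\omega'\in\Sp$ and $\delta:=(\omega'-\omega)/2$. Assume $|\delta_3|=\max_k|\delta_k|$, and set $D:=|\delta_3|\vee\frac45|\delta|$. Then
\[
|P(\omega')-P(\omega)|\le D\,(1-\delta_3^2).
\]
\end{lemma}

\begin{proposition}\label{p:breg}
For all $\omega,\omega'\in\Sp$,
\[
\mathcal B(\omega,\omega'):=\Phi(\omega')-\Phi(\omega)-\langle\sigma(\omega),E(\omega')-E(\omega)\rangle\ge\frac1{122}|\omega'-\omega|^2 .
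\]
\end{proposition}
\begin{proof}
{\bf Step 1.} An identity. Write $P=P(\omega)$, $P'=P(\omega')$ and $\delta=(\omega'-\omega)/2$. By \eqref{e:entries} we have $\tr\sigma=6P$ and
\[
\mathcal B=\sum_k\Big[\tfrac12(\omega_k'^4-\omega_k^4)-(1+\theta_k)\omega_k(\omega_k'+\omega_k'^3-\omega_k-\omega_k^3)\Big]-3(P'-P)^2 .
\]
The number
\[
a:=(1+\theta_k)(1+3\omega_k^2)-2\omega_k^2=2+3\sum_{i<j}\omega_i^2\omega_j^2+9P^2
\]
does not depend on $k$. We may therefore add $\frac a2(\omega_k'^2-\omega_k^2)$ to the $k$-th bracket without changing the sum. The bracket becomes a polynomial in $\omega_k'$ with a double root at $\omega_k$. Factoring it, we obtain
\[
2\mathcal B=\mathcal S-6(P'-P)^2,\qquad \mathcal S:=4\sum_k(1+T_k)\delta_k^2,
\]
where
\[
T_k:=\omega_k'^2+\theta_k(1-\omega_k^2-2\omega_k\omega_k')=(\omega_k'-\theta_k\omega_k)^2+\theta_k(1-\omega_k^2-\theta_k\omega_k^2).
\]
By \eqref{e:theta}, $T_k\ge0$. So $\mathcal S\ge|\omega'-\omega|^2$, and it suffices to prove
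\begin{equation}\label{e:goal}
6(P'-P)^2\le\tfrac{60}{61}\,\mathcal S .
\end{equation}

\noindent{\bf Step 2.} Proof of \eqref{e:goal}. Permuting coordinates, we may assume $|\delta_3|=\max_k|\delta_k|$. If $D=\frac45|\delta|$, Lemma~\ref{l:cubic} gives $6(P'-P)^2\le\frac{24}{25}\mathcal S$, which is enough. So let $D=|\delta_3|$.

Put $z=\omega_3$, $z'=\omega_3'$, $m=(\omega+\omega')/2$ and $s=m_3^2+\delta_3^2=(z^2+z'^2)/2$. Since $\langle m,\delta\rangle=0$ and $|m|^2+|\delta|^2=1$,
\[
m_3^2\delta_3^2\le(m_1^2+m_2^2)(\delta_1^2+\delta_2^2)\le(1-s)(|\delta|^2-\delta_3^2).
\]
This says that $(1-s)|\delta|^2\ge\delta_3^2(1-\delta_3^2)$. As $(1-s)(\frac34+\frac94s)\le1$, it follows that
\begin{equation}\label{e:S}
\mathcal S\ge4\big(|\delta|^2+T_3\delta_3^2\big)\ge4\delta_3^2(1-\delta_3^2)\big(\tfrac34+\tfrac94s+T_3\big).
\end{equation}
With $t=z^2$ and $\theta=\theta_3$, minimizing in $z'$ gives
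\begin{align*}
\tfrac34+\tfrac94s+T_3-\tfrac32(1-\delta_3^2)
&=\tfrac52z'^2-\big(2\theta+\tfrac34\big)zz'+\tfrac32t+\theta(1-t)-\tfrac34\\
&\ge\tfrac32t+\theta(1-t)-\tfrac25t\big(\theta+\tfrac38\big)^2-\tfrac34 .
\end{align*}
The last expression is concave in $\theta$, so by \eqref{e:theta} it is enough to bound it at $\theta=1-t$ and at $\theta=2(1-t)$. We use that $x(A-x)^2\le4A^3/27$ for $0\le x\le A$. The two values are then at least
\[
\tfrac{15}{16}-\tfrac8{135}\big(\tfrac{11}8\big)^3-\tfrac34>0.03
\qquad\text{and}\qquad
\tfrac{39}{32}-\tfrac4{135}\big(\tfrac{19}8\big)^3-\tfrac34>0.07 .
\]
Hence $\frac34+\frac94s+T_3\ge\frac32(1-\delta_3^2)+\frac1{40}\ge\frac{61}{60}\cdot\frac32(1-\delta_3^2)$. By \eqref{e:S} and Lemma~\ref{l:cubic},
\[
\mathcal S\ge\tfrac{61}{60}\cdot6\,\delta_3^2(1-\delta_3^2)^2\ge\tfrac{61}{60}\cdot6(P'-P)^2.\qedhere
\]
\end{proof}

\begin{theorem}\label{t:3d}
Let $n\ge3$, $p\in(1,\infty)$ and $\mu>0$. There is a smooth $f_\mu$ satisfying {\rm(Reg)} and {\rm(Conv)} such that the Lipschitz map
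\[
u(x)=\frac{(x_2x_3,\;x_1x_3,\;x_1x_2,\;0,\dots,0)}{\sqrt{x_1^2+x_2^2+x_3^2}}
\]
is a local minimizer of $\Fz$ in $B_1\subset\R^n$. Its singular set is $(\{0\}\times\R^{n-3})\cap B_1$.
\end{theorem}
\begin{proof}
Let first $n=3$. The off-diagonal entries in \eqref{e:entries} show that $E$ embeds $\Sp$ onto a smooth surface $K$. Let $\pi$ be a smooth map from a neighbourhood of $K$ to $\Sp$ with $\pi(E(\omega))=\omega$, and set
\[
h(\xi):=\Phi(\pi(\xi))+\big\langle\sigma(\pi(\xi)),\,\xi-E(\pi(\xi))\big\rangle .
\]
The function $\mathcal B(\omega,\cdot)$ is minimal at $\omega$, so $d\Phi=\langle\sigma,dE\rangle$ on $\Sp$. Therefore $h\circ E=\Phi$ and $\nabla h\circ E=\sigma$. Proposition~\ref{p:breg} now gives condition (a) of Lemma~\ref{l:ext}. Letting $\omega'\to\omega$, it also gives (b) with $S=K$. Since $\Div\sigma=0$, Corollary~\ref{c:real} applies. The strain is nonconstant and homogeneous of degree zero, so it is discontinuous at the origin.

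For $n>3$, compose $h$ with the projection onto the upper left $3\times3$ block.
\end{proof}

\section{Optimality of the estimate}\label{s:sharp}

By a null Lagrangian we mean a quadratic form $L$ on $\R^{N\times3}$ that is a linear combination of $2\times2$ minors. Then $\Div\nabla L(\nabla v)=0$ for every Lipschitz map $v$. For $h=L$, the left hand side in Lemma~\ref{l:ext}(a) equals $L(\xi'-\xi)$. We shall construct $v:B_2\subset\R^3\to\R^{20}$ and $L$ such that $L$ is positive on all nonzero differences of gradients of $v$. The basic null Lagrangian is
\[
L_0(\xi):=\tr(\xi^2)-(\tr\xi)^2,\qquad\xi\in\R^{3\times3}.
\]

\subsection{A profile of almost critical growth}

In the next lemma $\nabla Z$ decays like $|y|^{-\beta}$. Seen from far away, $Z$ resembles a singularity of homogeneity $1-\beta$, and $\beta=1/2$ is the threshold for the square integrability of its second derivatives.

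\begin{lemma}\label{l:Z}
Let $\beta\in(0,\frac12)$. There are $Z\in C^\infty(\R^3;\R^{14})$, a null Lagrangian $L_Z$ and constants $c,C>0$ such that, with $\mathcal K(y,y'):=L_Z(\nabla Z(y)-\nabla Z(y'))$,
\begin{itemize}
\item[(i)] $Z=0$ on $B_1$, and $|\nabla^jZ(y)|\le C(1+|y|)^{1-\beta-j}$ for $j=0,1,2$;
\item[(ii)] $\mathcal K\ge0$ everywhere;
\item[(iii)] $\mathcal K(y,y')\ge c|\nabla Z(y)-\nabla Z(y')|^2$ if $|y|,|y'|\ge\frac32$;
\item[(iv)] $\mathcal K(y,y')\ge c|y-y'|^2$ if $|y|,|y'|\in[\frac32,7]$;
\item[(v)] $\mathcal K(y,y')\ge c$ if $|y|\in[2,6]$ and $|y'|\notin[\frac32,7]$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $y=r\omega$ with $|\omega|=1$, and $t=\log r$. Dots denote derivatives in $t$, primes denote values at $y'$, and $\tau:=\langle\omega,\omega'\rangle$.

Choose a smooth function $\gamma(t)$ with $\int_\R\gamma\,dt=2\pi$ such that $e^{\beta t}\gamma(t)$ is nondecreasing, zero for $t\le0$, positive for $t>0$, and constant for $t\ge1$. In particular $\dot\gamma\ge-\beta\gamma$. Set
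\[
\vartheta(t):=\int_0^t\gamma\,ds,\qquad\nu=\nu_1+i\nu_2:=e^{i\vartheta}-1 .
\]
Identifying traceless symmetric $3\times 3$ matrices with $\R^5$, define
\[
Z(y):=\big(w(y),\;\gamma y,\;\nu_1y,\;\nu_2y\big),\qquad w(y):=r\gamma\,\big(\omega\otimes\omega-\tfrac13\Id\big).
\]
Then (i) holds, because $2\pi-\vartheta=\gamma/\beta$ for $t\ge1$. Let $L_1(\nabla w):=-\sum_jL_0(\nabla(we_j))$, where $e_1,e_2,e_3$ is the standard basis. Corresponding to the four blocks of $Z$, put
\[
L_Z(\xi_1,\xi_2,\xi_3,\xi_4):=\frac2{1-2\beta}\big(L_1(\xi_1)+L_0(\xi_2)\big)-\frac12L_0(\xi_3)-\frac12L_0(\xi_4).
\]

\noindent{\bf Step 1.} The bilinear forms. For a function $\psi(t)$ we have $\nabla(\psi y)=\psi\,\Id+\dot\psi\,\omega\otimes\omega$. Moreover,
\[
\partial_kw_{ij}=(\dot\gamma-\gamma)\omega_i\omega_j\omega_k+\gamma(\delta_{ik}\omega_j+\delta_{jk}\omega_i)-\tfrac13(\gamma+\dot\gamma)\delta_{ij}\omega_k .
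\]
Evaluating the symmetric bilinear forms of $L_0$ and $L_1$ on the gradients at $y$ and $y'$, we find
\begin{align}
L_0\big[\nabla(\psi y),\nabla(\psi y)'\big]&=-2(3\psi\psi'+\psi\dot\psi'+\dot\psi\psi')-(1-\tau^2)\dot\psi\dot\psi',\label{e:bil0}\\
L_1\big[\nabla w,\nabla w'\big]&=2\tau(3\gamma\gamma'+\gamma\dot\gamma'+\dot\gamma\gamma')+\tau(1-\tau^2)(\dot\gamma-\gamma)(\dot\gamma'-\gamma').\label{e:bil1}
\end{align}

\noindent{\bf Step 2.} The first two blocks. For $\psi=\gamma$ the sum of \eqref{e:bil0} and \eqref{e:bil1} vanishes when $\tau=1$. Hence the value $\mathcal K_1$ of $L_1+L_0$ on the difference of the gradients is $-2$ times that sum:
\[
\mathcal K_1=2(1-\tau)\Big\{(6-\tau-\tau^2)\gamma\gamma'+(2+\tau+\tau^2)(\gamma\dot\gamma'+\dot\gamma\gamma')+(1-\tau^2)\dot\gamma\dot\gamma'\Big\}.
\]
In terms of $\zeta:=\dot\gamma+\gamma/2\ge(\frac12-\beta)\gamma\ge0$, the expression in braces equals
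\[
\Big(4-2\tau-2\tau^2+\tfrac14(1-\tau^2)\Big)\gamma\gamma'+\Big(\tfrac32+\tau+\tfrac32\tau^2\Big)(\gamma\zeta'+\zeta\gamma')+(1-\tau^2)\zeta\zeta'.
\]
All three coefficients are nonnegative, and the second is at least $1$. Thus
\[
\mathcal K_1\ge2(1-2\beta)(1-\tau)\gamma\gamma'.
\]

\noindent{\bf Step 3.} The last two blocks. By \eqref{e:bil0} their contribution to $\mathcal K$ is
\[
\mathcal K_2=3|\nu-\nu'|^2+2\langle\nu-\nu',\dot\nu-\dot\nu'\rangle-(1-\tau^2)\langle\dot\nu,\dot\nu'\rangle .
\]
Assume $t\ge t'$ and let $\alpha:=\vartheta-\vartheta'\in[0,2\pi)$. Then $\langle\nu-\nu',\dot\nu-\dot\nu'\rangle=(\gamma-\gamma')\sin\alpha$. The function $\gamma+\beta\vartheta$ is nondecreasing with limit $2\pi\beta$, so
\[
-\beta\alpha\le\gamma-\gamma'\le\gamma\le\beta(2\pi-\alpha).
\]
We use the lower bound if $\alpha\le\pi$ and the upper bound if $\alpha>\pi$. Since $s\sin s\le4\sin^2(s/2)$ on $[0,\pi]$, in both cases $(\gamma-\gamma')\sin\alpha\ge-\beta|\nu-\nu'|^2$. As $|\dot\nu|=\gamma$, we obtain $\mathcal K_2\ge2|\nu-\nu'|^2-2(1-\tau)\gamma\gamma'$.

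\smallskip\noindent{\bf Step 4.} Conclusion. Steps 2 and 3 give
\begin{equation}\label{e:kernel}
\mathcal K(y,y')\ge2|\nu-\nu'|^2+\gamma\gamma'|\omega-\omega'|^2 .
\end{equation}
This proves (ii). It also proves (v), because $\vartheta$ increases strictly from $0$ to $2\pi$ for $t\geq0$.

For $r\ge\frac32$ we have $\gamma\ge cr^{-\beta}$, and $\vartheta$ is bounded away from $0$. So for $r,r'\ge\frac32$ we have $|\nu-\nu'|\ge c|\vartheta-\vartheta'|\ge c|r^{-\beta}-r'^{-\beta}|$. Then \eqref{e:kernel} yields
\[
\mathcal K(y,y')\ge c|G(y)-G(y')|^2,\qquad G(y):=r^{-\beta}\omega .
\]
This implies (iv). Finally, $G$ maps $\{r\ge\frac32\}$ diffeomorphically onto a punctured ball, on which $\nabla Z\circ G^{-1}$ has bounded derivative by (i). Hence $\nabla Z\circ G^{-1}$ is Lipschitz, and (iii) follows.
\end{proof}

\subsection{The self-similar construction}\label{ss:constr}

Fix $d\in(0,1)$, let $k:=3/d-1>2$, and apply Lemma~\ref{l:Z} with some $\beta\in(1/k,1/2)$. Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$, and put $\chi_j(y):=\chi(|y|-j)$. A constant $\eps\in(0,1)$, depending only on $\chi$, will be chosen in the proof of Lemma~\ref{l:est}. For small $R>0$ set
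\[
\mathcal Z:=4R\,\mathbb Z^3\cap B_{1/4},\qquad\lambda:=(\#\mathcal Z)^{-1/d},\qquad\rho:=R/\lambda,\qquad\eta:=\eps R,\qquad A:=\log(1/\eta).
\]
From now on the constants $c,C$ do not depend on $R$. Since $\#\mathcal Z$ is comparable to $R^{-3}$, the number $\rho$ is comparable to $R^{-k}$. As $k\beta>1$,
\begin{equation}\label{e:small}
A^7\rho^{-\beta}R^{-1}\to0\qquad\text{as }R\downarrow0 .
\end{equation}
We call the balls $B_R(b)$, $b\in\mathcal Z$, \emph{cells}. They lie in $B_{1/2}$ and have mutual distance at least $2R$.

Let $Z_\rho(y):=\big(1-\chi(2|y|/\rho-1)\big)Z(y)$. This map equals $Z$ on $B_{\rho/2}\supset B_7$ and vanishes outside $B_\rho$. By Lemma~\ref{l:Z}(i), $\nabla(Z_\rho-Z)$ is bounded by $C\rho^{-\beta}$ and has Lipschitz constant at most $C\rho^{-1-\beta}$. Thus $\mathcal K_\rho(y,y'):=L_Z(\nabla Z_\rho(y)-\nabla Z_\rho(y'))$ satisfies
\begin{align}
\mathcal K_\rho(y,y')&\ge\mathcal K(y,y')-C\rho^{-\beta}&&\text{for all }y,y',\label{e:cut1}\\
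\mathcal K_\rho(y,y')&\ge-C\rho^{-2-2\beta}|y-y'|^2&&\text{for }|y|,|y'|\ge\tfrac32 .\label{e:cut2}
\end{align}
In \eqref{e:cut2} the mixed term has been absorbed by Lemma~\ref{l:Z}(iii) and Young's inequality.

Set $Q:=\nabla P$ and $\MM(a):=\nabla^2P(a)$. The matrix $\MM(a)$ is symmetric, traceless and linear in $a$. We have
\[
\nabla Q=\MM,\qquad Q(b+z)=Q(b)+\MM(b)z+Q(z),\qquad L_0(\MM(a))=2|a|^2 .
\]
For $\ell\in B_1$ and $b\in\mathcal Z$ define two smooth maps with values in $\R^{14}\times\R^3\times\R^3$:
\begin{align*}
w_\ell(x)&:=\big(Z(x),\;Q(x),\;\MM(\ell)x\big),\\
U_{b,\ell}(y)&:=\Big(Z_\rho(y),\;\;(1-\chi_2)Q(y)+\chi_3\big(\MM(b)y+\lambda Q(y)\big),\;\;\eps(1-\chi_4)\MM(b)y+\eta^{1-\chi_5}\MM(\ell)y\Big).
\end{align*}
The gradient of the second block records the position $x$. The parameter $\ell$ records the cells visited at larger scales, and keeps the gradient images of different cells apart. By inspection,
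\begin{align}
w_\ell(b)+\lambda U_{b,\ell}(y)&=w_\ell(b+\lambda y)+\big(\lambda Z_\rho(y),0,0\big)&&\text{for }6\le|y|\le\rho,\label{e:out}\\
U_{b,\ell}(y)&=w_{\eps b+\eta\ell}(y)&&\text{for }|y|\le2 .\label{e:in}
\end{align}
Let $\mathcal L\subset B_1$ be the compact invariant set of the contractions $\ell\mapsto\eps b+\eta\ell$, $b\in\mathcal Z$ (cf.\ \cite{Hutchinson}). Thus $0\in\mathcal L$ and $\mathcal L=\bigcup_b(\eps b+\eta\mathcal L)$.

To \emph{refine} $w_\ell$ means to replace it, on each cell $B_R(b)$, by $w_\ell(b)+\lambda U_{b,\ell}((x-b)/\lambda)$. By \eqref{e:out} the result is smooth. By \eqref{e:in}, on $B_{2\lambda}(b)$ it is a rescaled copy of $w_{\eps b+\eta\ell}|_{B_2}$ plus a constant. Start from $w_0$ on $B_2$, refine it, then refine each of the copies so obtained, and continue in this way.

The resulting smooth maps are uniformly Lipschitz. They stabilize locally outside the invariant Cantor set $\mathcal C\subset B_{1/2}$ of the similarities $x\mapsto b+\lambda x$, $b\in\mathcal Z$. Hence they converge uniformly to a Lipschitz map
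\[
v:B_2\to\R^{20}
\]
that is smooth outside $\mathcal C$. Every neighbourhood of a point of $\mathcal C$ contains a copy of the annulus $\{1<|x|<2\}$, on which the first block of $\nabla v$ runs through the values of the nonconstant field $\nabla Z$. So $\nabla v$ has no continuous representative near such a point. The images of $\overline B_2$ under the similarities are disjoint, and therefore by \cite{Hutchinson}
\begin{equation}\label{e:dim}
\Sing(v)=\mathcal C,\qquad\dimH\mathcal C=\frac{\log\#\mathcal Z}{\log(1/\lambda)}=d .
\end{equation}

To describe the range of $\nabla v$, let $\mathcal O:=\overline B_2\setminus\bigcup_bB_{6\lambda}(b)$ and
\[
\Psi(x,\ell):=\Big(\nabla Z(x)+\sum_{b\in\mathcal Z}\nabla Z_\rho\big(\tfrac{x-b}\lambda\big),\;\MM(x),\;\MM(\ell)\Big).
\]
At most one summand in the first block is nonzero at any point. Outside $\mathcal C$ we have $\nabla v\in K:=K_1\cup K_2$, where
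\[
K_1:=\{\nabla U_{b,\ell}(y):\,2\le|y|\le6,\ b\in\mathcal Z,\ \ell\in\mathcal L\},\qquad
K_2:=\{\Psi(x,\ell):\,x\in\mathcal O,\ \ell\in\mathcal L\}.
\]
Both sets are compact. Finally, define the null Lagrangian
\[
L(\xi_1,\xi_2,\xi_3):=A^7L_Z(\xi_1)+L_0(\xi_2)+L_0(\xi_3).
\]

\subsection{Positivity on the range of the gradient}

\begin{lemma}\label{l:est}
For a suitable $\eps$ and all sufficiently small $R$ the following hold.
\begin{itemize}
\item[(i)] If $x,x'\in\mathcal O$ and $\ell,\ell'\in B_1$, then
\[
L\big(\Psi(x,\ell)-\Psi(x',\ell')\big)\ge|x-x'|^2+|\ell-\ell'|^2 .
\]
\item[(ii)] If $|y|,|y'|\in[\frac32,7]$, $b,b'\in\mathcal Z$ and $\ell,\ell'\in B_1$, then
\[
L\big(\nabla U_{b,\ell}(y)-\nabla U_{b',\ell'}(y')\big)\ge c\big(|y-y'|^2+|b-b'|^2+\eta^2|\ell-\ell'|^2\big).
\]
\item[(iii)] If $\xi\in K_1$ and $\xi'\in K$, then either $L(\xi-\xi')\ge1$, or $\xi'=\nabla U_{b',\ell'}(y')$ for some $|y'|\in[\frac32,7]$, $b'\in\mathcal Z$ and $\ell'\in\mathcal L$.
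\end{itemize}
\end{lemma}
\begin{proof}
{\bf Step 1.} Proof of (i). The last two blocks contribute $2|x-x'|^2+2|\ell-\ell'|^2$. We show that the contribution $I$ of the first block is at least $-|x-x'|^2$.

If neither point lies in a cell, then $I\ge0$ by Lemma~\ref{l:Z}(ii). So let $x=b+\lambda y$ lie in the cell $B_R(b)$.

If $|x'|\ge1$, then $|x-x'|\ge\frac12$. By \eqref{e:cut1}, $I=A^7\mathcal K_\rho(y,x')\ge-CA^7\rho^{-\beta}$, and we conclude by \eqref{e:small}.

If $|x'|<1$, write $x'=b'+\lambda y'$, where $b'$ is the centre of the cell containing $x'$, and $b'=b$ if there is no such cell. Then $|y|,|y'|\ge6$ and $I=A^7\mathcal K_\rho(y,y')$. Moreover $\lambda|y-y'|\le|x-x'|$: equality holds if $b=b'$, and otherwise $\lambda|y-y'|\le2R\le|x-x'|$. By \eqref{e:cut2},
\[
I\ge-CA^7\rho^{-2\beta}R^{-2}|x-x'|^2,
\]
and again we conclude by \eqref{e:small}.

\smallskip\noindent{\bf Step 2.} Proof of (ii). For a radial function $\phi$ and $a\in\R^3$ put
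\[
H_\phi(a):=\nabla\big(\phi(y)\,\MM(a)y\big)=\phi\,\MM(a)+r\,\partial_r\phi\;\big(\MM(a)\omega\big)\otimes\omega .
\]
Since $\MM(a)$ is symmetric and traceless, $L_0(H_\phi(a))=2\phi^2|a|^2+2r\phi\,\partial_r\phi\,|\MM(a)\omega|^2$. In particular,
\begin{equation}\label{e:mono}
L_0(H_\phi(a))\ge2\phi^2|a|^2\qquad\text{if $\phi$ is nonnegative and nondecreasing in $r$.}
\end{equation}
Now let $\phi:=\eta^{1-\chi_5}$, $\bar b:=b-b'$, $\bar\ell:=\ell-\ell'$, and let $L'$ be the sum of the two forms $L_0$ in $L$. The last two blocks of $\nabla U_{b,\ell}(y)-\nabla U_{b',\ell'}(y')$ equal $\Theta+\Xi$, where
\[
\Theta:=\big(H_{\chi_3}(\bar b),\;\eps H_{1-\chi_4}(\bar b)+H_\phi(\bar\ell)\big)
\]
is evaluated at $y$, and $\Xi$ comes from moving $y$ to $y'$ with $b',\ell'$ fixed. We have $|\nabla^j\phi|\le CA^j\phi$ for $j=1,2$. So, with $N^2:=|\bar b|^2+\phi(y)^2|\bar\ell|^2$,
\[
|\Theta|\le CAN,\qquad|\Xi|\le CA^2|y-y'| .
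\]
We claim that $L'(\Theta)\ge cN^2$, and distinguish three cases.
\begin{itemize}
\item If $|y|\ge5$, then $\Theta=(\MM(\bar b),H_\phi(\bar\ell))$, and \eqref{e:mono} applies.
\item If $4\le|y|\le5$, then $\phi=\eta$ and $\Theta=\big(\MM(\bar b),\,\eta\MM(\bar\ell)+\eps H_{1-\chi_4}(\bar b)\big)$. By Young's inequality,
\[
L'(\Theta)\ge2|\bar b|^2+\eta^2|\bar\ell|^2-C_0\eps^2|\bar b|^2,
\]
where $C_0$ depends only on $\chi$. We fix $\eps$ so that $C_0\eps^2\le1$.
\item If $|y|\le4$, then $\phi=\eta$ and $\Theta=\big(H_{\chi_3}(\bar b),\,\MM(\eps\bar b+\eta\bar\ell)\big)$. By \eqref{e:mono}, $L'(\Theta)\ge2|\eps\bar b+\eta\bar\ell|^2$. This settles the case $\bar b=0$. Otherwise $|\bar b|\ge4R$, so $\eta|\bar\ell|\le2\eps R\le\eps|\bar b|/2$, and the claim follows.
\end{itemize}
By the claim and Young's inequality, $L'(\Theta+\Xi)\ge\frac c2N^2-CA^6|y-y'|^2$. The first block contributes at least $cA^7|y-y'|^2$ by Lemma~\ref{l:Z}(iv). Since $\phi\ge\eta$ and $A\to\infty$ as $R\downarrow0$, (ii) follows.

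\smallskip\noindent{\bf Step 3.} Proof of (iii). We may assume $\xi'=\Psi(x',\ell')\in K_2$. If $|x'|\ge\frac32$, write $\ell'=\eps b'+\eta\ell''$ with $b'\in\mathcal Z$ and $\ell''\in\mathcal L$. Then $\xi'=\nabla U_{b',\ell''}(x')$ by \eqref{e:in}. If $x'=b'+\lambda y'$ with $b'\in\mathcal Z$ and $6\le|y'|\le7$, then $\xi'=\nabla U_{b',\ell'}(y')$ by \eqref{e:out}.

In all other cases the first block of $\xi'$ is $\nabla Z_\rho(y')$ for some $y'$ with $|y'|\notin[\frac32,7]$. The last two blocks are bounded by $CA$ on $K$. By Lemma~\ref{l:Z}(v) and \eqref{e:cut1},
\[
L(\xi-\xi')\ge A^7(c-C\rho^{-\beta})-CA^2\ge1
\]
for small $R$.
\end{proof}

From now on $R$ is fixed so that Lemma~\ref{l:est} holds.

\begin{proposition}\label{p:K}
The set $K$ and the function $h=L$ satisfy conditions {\rm(a)} and {\rm(b)} of Lemma~\ref{l:ext}.
\end{proposition}
\begin{proof}
For two points of $K_2$, condition (a) follows from Lemma~\ref{l:est}(i). If one of the points is in $K_1$, it follows from (ii) and (iii).

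To check (b), let first $\xi=\nabla U_{b,\ell}(y)\in K_1$. If $\xi'\in K$ is close to $\xi$, then $L(\xi-\xi')$ is small. By (iii) and (ii), and since $\mathcal Z$ is finite, $\xi'=\nabla U_{b,\ell'}(y')$ with the same $b$ and with $(y',\ell')$ close to $(y,\ell)$. The map $(y',\ell')\mapsto\nabla U_{b,\ell'}(y')$ is smooth on $\R^3\times B_1$. By (ii), $L$ is positive on the image of every nonzero vector under its differential at $(y,\ell)$. So this map embeds a neighbourhood of $(y,\ell)$ onto a submanifold $S$ as required.

If $\xi=\Psi(x,\ell)\in K\setminus K_1$, then $x$ is an interior point of $\mathcal O$, because boundary points give elements of $K_1$ by \eqref{e:out} and \eqref{e:in}. All points of $K$ near $\xi$ belong to $K_2$. The same argument applies to the map $\Psi$, with (i) in place of (ii).
\end{proof}

\subsection{Minimizers with large singular sets}

\begin{theorem}\label{t:gradient}
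Let $n\ge3$ and $s\in(n-3,n-2)$. There are a smooth uniformly convex function $F:\R^{20\times n}\to\R$ with bounded Hessian and a Lipschitz local minimizer $v:B_1\subset\R^n\to\R^{20}$ of $\int F(\nabla v)\,dx$ such that $\dimH\Sing(v)=s$.
\end{theorem}
\begin{proof}
Take $d=s-n+3$ in Section~\ref{ss:constr}. By Proposition~\ref{p:K} and Lemma~\ref{l:ext} with $p=2$ and $\mu=1$, there is a smooth uniformly convex $F$ on $\R^{20\times3}$, with bounded Hessian, such that $\nabla F-\nabla L$ is constant on $K$. Then $\Div\nabla F(\nabla v)=0$, so $v$ is a minimizer by convexity. For $n=3$ we conclude by \eqref{e:dim}.

For $n>3$, extend $v$ constantly in the new variables and add $\sum_{j>3}|\partial_jv|^2$ to the integrand. The singular set is $(\mathcal C\times\R^{n-3})\cap B_1$, which has dimension $d+n-3=s$.
\end{proof}

\begin{theorem}\label{t:sharp}
Let $n\ge20$, $p\in(1,\infty)$, $\mu>0$ and $s\in[n-3,n-2)$. There are a smooth $f_\mu$ satisfying {\rm(Reg)} and {\rm(Conv)} and a Lipschitz local minimizer $u$ of $\Fz$ in $B_1\subset\R^n$ such that
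\[
\dimH\Sing(u)=s .
\]
Consequently the supremum of $\dimH\Sing(u)$, over all integrands and minimizers as in Theorem~\ref{t:CFI}, equals $n-2$ and is not attained.
\end{theorem}
\begin{proof}
The case $s=n-3$ is Theorem~\ref{t:3d}. Otherwise let $v$, $K$ and $L$ be as above, with $d=s-n+3$.

Order the components of $v$ so that the first three are those coming from the block $\gamma y$ of $Z$. Cutting off a field of the form $\psi(|y|)y$ radially leaves its gradient symmetric, so the upper $3\times3$ block of every $\xi\in K$ is symmetric. The form $L$ depends on this block only through a multiple of $L_0$, and $\nabla L_0(\zeta)=2(\zeta^T-(\tr\zeta)\Id)$. Hence the upper block of $\nabla L(\xi)$ is symmetric as well.

Set $u(x):=\big(v(x_1,x_2,x_3),0,\dots,0\big)\in\R^n$. For $\xi\in\R^{20\times3}$, let $\iota(\xi)$ be the symmetric part of the $n\times n$ matrix obtained by completing $\xi$ with zeros, so that $e(u)=\iota(\nabla v)$. Define $\Pi:\R^{n\times n}_\sym\to\R^{20\times3}$ by
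\[
\Pi(E)_{ij}:=E_{ij}\quad(i\le3),\qquad\Pi(E)_{ij}:=2E_{ij}\quad(4\le i\le20).
\]
Then $\Pi\circ\iota$ is the identity on $K$. By Proposition~\ref{p:K}, the set $\iota(K)$ and the function $h:=L\circ\Pi$ satisfy (a) and (b).

The first three columns of the symmetric matrix $\nabla h(e(u))$ are those of $\nabla L(\nabla v)$, completed with zeros, and this matrix does not depend on $x_4,\dots,x_n$. Therefore $\Div\nabla h(e(u))=0$, and Corollary~\ref{c:real} applies. By \eqref{e:dim}, $\Sing(u)=(\mathcal C\times\R^{n-3})\cap B_1$ has dimension $s$. The last assertion follows from Theorem~\ref{t:upper}.
\end{proof}

\appendix
\section{Technical results}\label{a:tech}

\begin{proof}[Proof of Lemma~\ref{l:ext}]
{\bf Step 1.} Convexity near $K$. Let $\xi\in K$ and let $S$ be as in (b). The function $\dist^2(\cdot,S)$ is smooth near $\xi$, and its Hessian at $\xi$ is twice the projection onto $(T_\xi S)^\perp$. So $h+C\dist^2(\cdot,S)$ has positive definite Hessian near $\xi$ if $C$ is large.

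Multiply $C\dist^2(\cdot,S)$ by a nonnegative cut-off function with small support, equal to one near $\xi$. This gives a smooth function $\psi_\xi\ge0$ that vanishes on $K$. Hence $\nabla\psi_\xi=0$ and $\nabla^2\psi_\xi\ge0$ on all of $K$. By compactness, adding finitely many such functions to $h$ gives a function $h_1$ with $h_1=h$, $\nabla h_1=\nabla h$ and $\nabla^2h_1>0$ on $K$.

Let $\varphi(\xi):=(\mu+|\xi|^2)^{p/2}$. There are $\eps>0$ and a bounded open set $U\supset K$ such that $h_2:=h_1-\eps\varphi$ satisfies
\begin{equation}\label{e:tangent}
h_2(\xi')\ge h_2(\xi)+\langle\nabla h_2(\xi),\xi'-\xi\rangle\qquad\text{for all }\xi,\xi'\in\overline U .
\end{equation}
Indeed, otherwise the inequality would fail along sequences $\eps_j\downarrow0$, $\xi_j\to\xi\in K$, $\xi_j'\to\xi'\in K$. This contradicts (a) if $\xi\ne\xi'$, and $\nabla^2h_1(\xi)>0$ if $\xi=\xi'$.

\smallskip\noindent{\bf Step 2.} Extension. Let $G(\xi')$ be the supremum over $\xi\in\overline U$ of the right hand side of \eqref{e:tangent}. Then $G$ is convex and Lipschitz on $X$, and $G=h_2$ on $\overline U$. If $\mu>0$, set $G_1:=G\vee(\varphi-C)$. If $\mu=0$, shrink $U$, choose a linear function $l$ with $l\ge2$ on $\overline U$, and set $G_1:=G\vee(\varphi-C)\vee C(1-l)$.

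For large $C$ the convex function $G_1$ equals $h_2$ on $U$. It equals $\varphi-C$ outside a compact set, because $p>1$. If $\mu=0$, it is affine near the origin.

\smallskip\noindent{\bf Step 3.} Smoothing (cf.\ \cite{Ghomi}). Let $\zeta$ be a smooth function supported in the open set where $G_1$ is smooth. We take $\zeta=1$ near $K$, outside a compact set and, if $\mu=0$, near the origin. With a standard mollifier $\varrho_\delta$, put
\[
G_2:=G_1*\varrho_\delta+\zeta\,(G_1-G_1*\varrho_\delta).
\]
This function is smooth, and it equals $G_1$ where $\zeta=1$. On the compact support of $1-\zeta$, the first summand is convex and the second tends to zero in $C^2$ as $\delta\downarrow0$. Hence for small $\delta$ the function $\eps\varphi+G_2$ has positive definite Hessian there.

It follows that $\eps\varphi+G_2$ satisfies (Reg) and the two bounds in (Conv), and it coincides with $h_1$ near $K$. Subtracting its tangent affine function at the origin gives $f_\mu$.
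\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:cubic}]
Exchanging $\omega$ and $\omega'$, we may assume $\delta_3\ge0$. Let $m:=(\omega+\omega')/2$. Then $\langle m,\delta\rangle=0$, $|m|^2+|\delta|^2=1$, and
\[
P(\omega')-P(\omega)=2\langle\nabla P(m),\delta\rangle+2P(\delta).
\]
We have $2|P(\delta)|\le\delta_3(\delta_1^2+\delta_2^2)\le D(|\delta|^2-\delta_3^2)$. It therefore suffices to prove $2|\langle\nabla P(m),\delta\rangle|\le D|m|^2$. Changing the signs of both $m_1$ and $\delta_1$ changes the sign of $\langle\nabla P(m),\delta\rangle$, so only one of the two inequalities needs to be checked.

Adding $2m_3\langle m,\delta\rangle=0$, we get
\begin{align*}
D|m|^2+2\langle\nabla P(m),\delta\rangle
={}&\frac{D-\delta_3}2(m_1-m_2)^2+\frac{D+\delta_3}2(m_1+m_2)^2\\
&+(D+2\delta_3)m_3^2+2(\delta_1+\delta_2)\,m_3(m_1+m_2).
\end{align*}
The first term is nonnegative. The other three form a nonnegative quadratic form in $m_1+m_2$ and $m_3$. Indeed, $D\ge\frac45|\delta|$ and $\delta_3\ge|\delta|/\sqrt3$, so
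\[
\frac{D+\delta_3}2\,(D+2\delta_3)\ge\frac12\Big(\frac45+\frac1{\sqrt3}\Big)\Big(\frac45+\frac2{\sqrt3}\Big)|\delta|^2\ge\frac43|\delta|^2\ge(\delta_1+\delta_2)^2 .\qedhere
\]
\end{proof}

\end{document}
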